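\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\hol}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[Stably rational double solids]{On the stable rationality of nodal quartic double solids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that there are stably rational quartic double solids with exactly $\delta$ nodes, for each $\delta\in\{1,3,4,5,6,7\}$. Blowing up the node of a one-nodal example gives a smooth Fano threefold in the Mori--Mukai family 2-8 which is stably rational and not rational. We also characterize our examples among the conic bundles with sextic discriminant, and we point out the cases that remain open.
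\end{abstract}

\maketitle

\section{Introduction}

Let $k$ be a field of characteristic zero in which $-3=\theta^2$ is a square. In the discussion of earlier work, and from Section \ref{nodal} on, we take $k=\CC$.

A {\bf quartic double space} of dimension $n$ is a double cover $z^2=F$ of $\PP^n$, where $F$ is a quartic form. For $n=3$ it is called a {\bf quartic double solid}. Its singular points lie over those of $\{F=0\}$, and it is said to be {\bf nodal} if all of them are ordinary double points.

Every monic cubic polynomial can be translated to the normal form
$$g(x)=x^3-3mx-f ,$$
whose discriminant is $-27(f^2-4m^3)$. Its roots $\rho_1,\rho_2,\rho_3$ satisfy $\rho_j+\rho_h=-\rho_i$ and $\rho_j\rho_h=\rho_i^2-3m$ for $\{i,j,h\}=\{1,2,3\}$, whence
\begin{equation}\label{roots}
\rho_i^2-4m=\Big(\frac{\rho_j-\rho_h}{\theta}\Big)^2 .
\end{equation}
We build a quartic form out of $g(x)$ and $x^2-4m$. Let $n\geq 3$, and let $(x:u:t_0:\dots:t_{n-2})$ be coordinates on $\PP^n$.

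\begin{defin}
Let $m,f\in k[t_0,\dots,t_{n-2}]$ be forms of degrees $2$ and $4$, such that $m\neq0$ and $D:=f^2-4t_0^2m^3\neq 0$. The {\bf Chebyshev double space} $X_{m,f}$ is the quartic double space
\begin{equation}\label{X}
z^2=(x^2-4m)\,u^2+t_0\,(x^3-3mx)-f .
\end{equation}
\end{defin}

Quartic double solids have been a testing ground for rationality questions since Artin and Mumford \cite{AM72} found ten-nodal ones which are not stably rational. For a small number $\delta$ of nodes the following is known:
\begin{itemize}
\item no nodal quartic double solid with $\delta\le 6$ is rational (Cheltsov, Przyjalkowski and Shramov \cite{CPS19});
\item for each $\delta\le 7$, the very general one is not stably rational (Voisin \cite{Vo15}).
\end{itemize}

Hassett and Tschinkel \cite{HT19} went on to prove that a very general irrational Fano threefold is not stably rational, leaving aside those birational to cubics. Cubics were then treated by Engel, de Gaay Fortman and Schreieder \cite{EGS25}.

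These theorems leave open whether the same families have \emph{special} members which are stably rational. The first stably rational irrational threefolds are due to Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{BCSS85}, and Hassett, Kresch and Tschinkel \cite{HKT23} deformed such threefolds to stably irrational ones. Recently Tschinkel and Zhang \cite{TZ26} found stably rational smooth cubic threefolds. As far as we know, the families birational to cubics were up to now the only families of irrational smooth Fano threefolds known to have a stably rational member.

Our main result solves the problem for six of the eight values of $\delta$ in Voisin's theorem.

\begin{theorem}\label{main}
For each $\delta\in\{1,3,4,5,6,7\}$ there is a stably rational nodal complex quartic double solid with exactly $\delta$ nodes. For $\delta=1$ one can take
$$z^2=(x^2-4t_0t_1)\,u^2+t_0x^3-3t_0^2t_1x-t_0^4-t_1^4 .$$
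Its blow-up at the node is a smooth Fano threefold in the family 2-8 of Mori and Mukai which is stably rational and not rational.
\end{theorem}

Thus stable rationality is not a deformation invariant in the family 2-8, although all its members are irrational. The examples come from the next statement.

\begin{theorem}\label{stable}
Every Chebyshev double space is stably rational over $k$.
\end{theorem}

We do not settle the other two values of $\delta$.

\begin{question}
Is there a stably rational quartic double solid which is smooth? Is there one with exactly two nodes?
\end{question}

Let us outline the proof and compare it with the case of cubics.

The essential tool is the criterion of \cite{TZ26} for the stable rationality of a quartic del Pezzo surface over a non-closed field. Equivalently, it concerns cubic surfaces with a line, which are conic bundles with five singular fibres. A cubic threefold is birational to a conic bundle over $\PP^2$ with quintic discriminant, so a general pencil of lines produces such a surface over $\CC(\PP^1)$. The use of \eqref{roots} to control the Galois action is also taken from Tschinkel and Zhang \cite[Proposition 5.1]{TZ26}.

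Projecting a quartic double solid from a node gives instead a discriminant of degree six. A general pencil of lines now gives a surface of degree two, to which the criterion does not apply. We therefore centre the pencil \emph{on} the discriminant, so that one of the six singular fibres is constant and splits. In \eqref{X} the discriminant is the union of a conic and a quartic, and the centre is a hyperflex of the quartic. We obtain a cubic surface with a line, which acquires a Galois-stable pair of skew lines over an extension of degree $1$ or $3$. This is enough to verify the criterion. The nodes are then read off from the multiple roots of $D$.

In Section \ref{special} we show that, for pencils centred at a smooth point of the sextic discriminant of a standard conic bundle, this configuration is the only one that works. In particular such pencils cannot answer the following.

\begin{question}
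Is some smooth divisor of bidegree $(2,2)$ in $\PP^2\times\PP^2$ stably rational?
\end{question}

\section{Proof of Theorem \ref{stable}}\label{proof}

Set $X:=X_{m,f}$ and $K:=k(t_1/t_0,\dots,t_{n-2}/t_0)$. In this section we work in the chart $t_0=1$. Thus $m,f$ and $D=f^2-4m^3$ are elements of $K$ with $mD\neq0$, and $g(x)=x^3-3mx-f$ lies in $K[x]$.

\begin{lemma}\label{lem1}
The field $k(X)$ is the function field of the cubic surface $S\subset\PP^3_K$ with equation
\begin{equation}\label{S}
s\,(w^2+4mu^2)+2xuw=x^3-3mxs^2-fs^3 .
\end{equation}
This surface is smooth.
\end{lemma}

\begin{proof}
We have $k(X)=K(x,u,z)$, with the single relation
\begin{equation}\label{aff}
z^2-(x^2-4m)u^2=g(x).
\end{equation}
The substitution $z=w+xu$ turns the left hand side into $w^2+2xuw+4mu^2$. Hence it identifies \eqref{aff} with the affine part $s=1$ of $S$.

At a singular point of \eqref{aff} we would have $z=0$ and $(x^2-4m)u=0$, hence $g(x)=0$. The resultant of $g$ and $x^2-4m$ is $D\ne0$, so $u=0$. Then $g'(x)=0$, although the discriminant of $g$ is $-27D\neq 0$. So the affine part is smooth.

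The section of $S$ by the plane $s=0$ is the curve $x(2uw-x^2)=0$, which is singular only at the two points where $x=uw=0$. At these points the derivative of \eqref{S} with respect to $s$ is $w^2+4mu^2\neq0$.
\end{proof}

\begin{rem}\label{conic}
The surface $S$ contains the line $L=\{x=s=0\}$. The conics residual to $L$ in the planes through $L$ are the fibres of a morphism $S\to\PP^1_K$, whose restriction to $L$ has degree $2$. Contracting $L$ gives a smooth quartic del Pezzo surface $S_4$ over $K$, and the image of $L$ is a $K$-point of $S_4$.
\end{rem}

\begin{lemma}\label{lem2}
If $g$ has a root in an extension $K'$ of $K$, then $S$ is rational over $K'$.
\end{lemma}

\begin{proof}
Let $\rho_1\in K'$, $\rho_2$, $\rho_3$ be the roots of $g$. They are distinct. The conic residual to $L$ in the plane $x=\rho_is$ is
$$(w+\rho_iu)^2=(\rho_i^2-4m)u^2 .$$
By \eqref{roots}, the surface $S$ therefore contains the lines
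\begin{align*}
L_2&=\{x=\rho_2s,\ \ \theta(w+\rho_2u)=(\rho_1-\rho_3)u\},\\
L_3&=\{x=\rho_3s,\ \ \theta(w+\rho_3u)=(\rho_1-\rho_2)u\}.
\end{align*}
They lie in different fibres of $S\to\PP^1$, so they are skew. The absolute Galois group of $K'$ fixes $\theta$ and $\rho_1$, and so it preserves the pair $\{L_2,L_3\}$.

We conclude by the classical construction. A general point of a general plane $\Pi\subset\PP^3_{K'}$ lies on a unique line meeting $L_2$ and $L_3$. Taking the third intersection of this line with $S$ defines a birational map $\Pi\dashrightarrow S$ over $K'$.
\end{proof}

We write $\overline V$ for the base change of a $K$-variety $V$ to an algebraic closure of $K$. For smooth projective geometrically rational surfaces, the group $H^1(K',\Pic\overline V)$ is a $K'$-birational invariant, and it vanishes if $V$ is $K'$-rational (see \cite{Ma86}).

\begin{lemma}\label{lem3}
For every finite extension $K'$ of $K$ we have $H^1(K',\Pic\overline S)=0$.
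\end{lemma}

\begin{proof}
The cubic $g$ has a root in an extension $K''/K'$ of degree $1$ or $3$. By Lemma \ref{lem2}, $H^1(K'',\Pic\overline S)=0$. By restriction and corestriction, $H^1(K',\Pic\overline S)$ is killed by $3$.

Next, $S\times_{\PP^1}L$ is a conic bundle over $L\cong\PP^1_K$ with a section, so it is $K$-rational. Let $V$ be a resolution of its singularities, and let $\pi:V\to S$ be the induced morphism, which has degree $2$. On $\Pic\overline S$ we have $\pi_*\pi^*=2$. So multiplication by $2$ on $H^1(K',\Pic\overline S)$ factors through $H^1(K',\Pic\overline V)=0$.

A group killed by $2$ and by $3$ is zero.
\end{proof}

To finish, we use the following result.

\begin{theorem}[{\bf Tschinkel--Zhang} {\cite[Corollary 1.2]{TZ26}}]\label{TZ}
Let $V$ be a smooth quartic del Pezzo surface over a field $K$ of characteristic zero. Then $V$ is stably rational over $K$ if and only if $V(K)\neq\emptyset$ and $H^1(K',\Pic\overline V)=0$ for all finite extensions $K'/K$.
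\end{theorem}

By Remark \ref{conic} and Lemma \ref{lem3}, the surface $S_4$ satisfies both conditions. Hence $K(S)=K(S_4)$ becomes purely transcendental over $K$ after adjoining finitely many variables. Since $k(X)=K(S)$ and $K$ is purely transcendental over $k$, Theorem \ref{stable} follows. \qed

\section{Nodal double solids and their rationality}\label{nodal}

From now on $k=\CC$, and in this section $n=3$. We first recall the result which gives irrationality.

\begin{theorem}[{\bf Cheltsov--Przyjalkowski--Shramov} {\cite[Theorem 1.2]{CPS19}}]\label{CPS}
A nodal complex quartic double solid with at most six nodes is not rational.
\end{theorem}

It remains to locate the singular points of $X_{m,f}$. Here $D$ is a binary form of degree $8$.

\begin{proposition}\label{sing}
Assume that $m$ has two distinct roots in $\PP^1$, that $t_0$ does not divide $f$, and that all roots of $D$ have multiplicity at most $2$. Let $a$ be the number of double roots of $D$ at which $m\neq0$, and $b$ the number of those at which $m=0$. Then $X_{m,f}$ is nodal, with exactly $1+3a+2b$ nodes.
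\end{proposition}

\begin{proof}
Let $F$ be the right hand side of \eqref{X}. It suffices to prove the assertion for the surface $\{F=0\}\subset\PP^3$. At a singular point we have
\begin{equation}\label{Fu}
F_u=2(x^2-4m)u=0 .
\end{equation}

Consider first the plane $t_0=0$. There \eqref{Fu} and $F=0$ give $f=0$. Hence $t_1=0$, and then $xu=0$. At the point with $u=0$ we have $F_{t_0}=x^3\neq0$. The other point is
$$P=\{x=t_0=t_1=0\}.$$
It is a node, because its tangent cone $x^2-4m$ has rank $3$.

Now put $t_0=1$ and $\tau=t_1$, so that
$$F=(x^2-4m)u^2+x^3-3mx-f,\qquad F_x=2xu^2+3(x^2-m).$$
We look for singular points over a given value $\tau_0$ of $\tau$.

\smallskip
Case 1): $m(\tau_0)\neq0$.

For $\tau$ near $\tau_0$, the function $F$ of $(x,u)$ has six critical points. There are three for each of the two branches $r=r(\tau)$ of $\sqrt m$, namely
$$(x,u)=(-r,0),\qquad (x,u)=\big(2r,\pm\tfrac32\sqrt{-r}\,\big).$$
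They are nondegenerate. Indeed, at the first one $F_{xx}=-6r$, $F_{uu}=-6r^2$ and $F_{xu}=0$, while at the other two $F_{uu}=0$ and $F_{xu}=4xu\neq0$. At all three the value of $F$ is $2r^3-f$. By the Morse lemma with parameters, near each of them we can write
$$F=\xi\eta+2r(\tau)^3-f(\tau)$$
in suitable local coordinates $\xi,\eta,\tau$.

We have $D=(f-2r^3)(f+2r^3)$, and at most one of the factors vanishes at $\tau_0$. Hence there are three nodes over $\tau_0$ if $\tau_0$ is a double root of $D$, and there is no singular point otherwise.

\smallskip
Case 2): $m(\tau_0)=0$.

The equations $F_u=F_x=0$ force $x=0$, and then $F=0$ means $f(\tau_0)=0$. This happens exactly when $\tau_0$ is a root of $D$, and such a root is multiple. Since its multiplicity is $2$, we get $f'(\tau_0)\neq0$. Also $m'(\tau_0)\neq0$ by hypothesis.

The remaining equation $F_\tau=-4m'u^2-f'=0$ then has two solutions, both with $u\neq0$. At these points $F_{uu}=F_{xu}=0$, so the Hessian determinant is
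$$-F_{xx}F_{u\tau}^2=-2u^2\,(8m'u)^2\neq0 .$$
Thus we get two nodes over $\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the following pairs $(m,f)$, written in the chart $t_0=1$.
$$
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c}
m & f & (a,b) & \delta\\ \hline
\tau & \tau^4+1 & (0,0) & 1\\
\tau & \tau^4+\tau & (0,1) & 3\\
\tau & (3\tau^4+5)/4 & (1,0) & 4\\
\tau^2-1 & \tau^4-1 & (0,2) & 5\\
\tau & (\tau^4+5\tau)/3 & (1,1) & 6\\
\tau^2-1 & (\tau^2-1)^2+27/16 & (2,0) & 7
\end{array}
$$
In each row the form $m$, which is $t_0t_1$ or $t_1^2-t_0^2$, has distinct roots, and $f$ has degree $4$ in $\tau$. We must determine the multiple roots of $D$.

Suppose that $m=\tau$. Then $D(r^2)=h(r)h(-r)$, where $h(r)=f(r^2)-2r^3$. The two factors have no common root other than $0$. So the nonzero roots of $D$ correspond, with their multiplicities, to the nonzero roots of $h$. Moreover $\tau=0$ is a double root of $D$ in the rows $\delta=3,6$, and is not a root in the rows $\delta=1,4$.
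\begin{itemize}
\item For $\delta=1$ we have $h=r^8-2r^3+1$. A multiple root would satisfy $r^5=3/4$ and $r^3=4/5$, which is impossible.
\item For $\delta=3$ we have $h=r^2(r^6-2r+1)$. A nonzero multiple root would satisfy $r^5=1/3$ and $r=3/5$, which is impossible.
\item For $\delta=4$ we have $4h=3r^8-8r^3+5$. The multiple roots are given by $r^5=r^3=1$. So $r=1$ is the only one, and it is double.
\item For $\delta=6$ we have $3h=r^2(r^6-6r+5)$. The only nonzero multiple root is $r=1$, and it is double.
\end{itemize}

Suppose that $m=\tau^2-1$. For $\delta=5$ we have
$$D=(\tau^2-1)^2(\tau^4-2\tau^2+5),$$
and the last factor has four distinct roots, different from $\pm1$. For $\delta=7$ we have
$$D=\big(m^2+\tfrac{27}{16}\big)^2-4m^3=\big(m-\tfrac94\big)^2\big(m^2+\tfrac12m+\tfrac9{16}\big).$$
The last factor has two distinct non-real roots, and $\tau\mapsto m(\tau)$ is unramified where $m\neq-1$. So the multiple roots of $D$ are the two solutions of $m=9/4$, and they are double.

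By Proposition \ref{sing} the number of nodes is as stated in the table. All six double solids are stably rational by Theorem \ref{stable}.

Finally let $\delta=1$, and let $Y$ be the blow-up of $X_{m,f}$ at its node. Let $V$ be the blow-up of $\PP^3$ at $P$, with exceptional divisor $E$, and let $H$ be the pull-back of the class of a plane. Then $Y$ is the double cover of $V$ branched along the strict transform of $\{F=0\}$, which is a smooth member of $|4H-2E|=|-K_V|$. Hence $Y$ is smooth, and $-K_Y$ is the pull-back of the ample class $2H-E$. This is the description of the family 2-8 in \cite{MM81}. By Theorem \ref{CPS}, $Y$ is not rational.
\end{proof}

\begin{rem}
Theorem \ref{CPS} shows that the examples with $\delta=3,4,5,6$ are irrational as well. We make no claim about the rationality of the example with seven nodes.
\end{rem}

\section{Special geometry of $X_{m,f}$}\label{special}

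Let $X_{m,f}$ be a threefold as in Proposition \ref{sing}, with only one node. The projection from the node is a conic bundle over the plane with coordinates $(x:t_0:t_1)$. Its discriminant is the union of the smooth curves
$$B=\{x^2=4m\},\qquad \Gamma=\{t_0(x^3-3mx)=f\}.$$
The pencil used in Section \ref{proof} has centre $o=(1:0:0)$. This point is a {\bf hyperflex} of $\Gamma$: the tangent line $t_0=0$ meets $\Gamma$ only at $o$.

\begin{rem}
The one-nodal examples have at least five moduli. Indeed, the pairs $(m,f)$ depend on $8$ parameters. The branch quartic determines $B$ and $\Gamma$ up to a projectivity of the plane, and $\Gamma$ has finitely many hyperflexes. Once $o$ is chosen, the line $t_0=0$ is the tangent to $\Gamma$ at $o$, and the line $x=0$ is the polar of $o$ with respect to $B$. The projectivities preserving $o$ and these two lines form a group of dimension $3$.
\end{rem}

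We now show that this configuration is forced. A conic bundle $\pi:Y\to\PP^2$ is {\bf standard} if $Y$ is smooth and projective, and $\pi$ is flat of relative Picard number one. Its discriminant $\Delta$ then has at most nodes, and the nodes are the points over which the conic has rank one. The components of the singular fibres define an irreducible double cover of the normalization of each component of $\Delta$. This cover is branched exactly at the points lying over the nodes of $\Delta$ (see \cite{Be77}). Since the Brauer group of $\PP^2$ vanishes, these covers determine the generic conic (see \cite{AM72}).

For $o\in\PP^2$, let $S_o$ be the inverse image in $Y$ of the generic line through $o$. It is a surface over $K=\CC(\PP^1)$.

\begin{proposition}\label{converse}
Let $\pi:Y\to\PP^2$ be a standard conic bundle whose discriminant $\Delta$ has degree $6$, and let $o$ be a smooth point of $\Delta$. Then $S_o$ is stably rational over $K$ if and only if, in suitable coordinates with $o=(1:0:0)$, the threefold $Y$ is birational over $\PP^2$ to some $X_{m,f}$.
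\end{proposition}

\begin{proof}
The condition is sufficient by Section \ref{proof}. Assume conversely that $S_o$ is stably rational.

A component of $\Delta$ of degree $d$ with $\nu$ nodes carries $d(6-d)+2\nu$ branch points. This number is even, so $d$ is even.

The surface $S_o$ is a conic bundle with six singular fibres. The components of the fibre over $o$ are defined over $\CC$. Contracting one of them gives a relatively minimal conic bundle with five singular fibres. By theorems of Iskovskikh (see \cite{Is79} and \cite{MT86}), such a surface is not $K$-rational, and it is a smooth cubic surface fibred by the conics residual to a $K$-line. Contracting this line gives a quartic del Pezzo surface with a $K$-point. It is minimal, because it is not rational, and it satisfies the cohomological condition of Theorem \ref{TZ}.

For such a surface there are four possible Galois actions on the components of the five fibres (\cite{KST89}; they are listed in \cite[Proposition 4.1]{TZ26}). In each of them three of the fibres form an orbit, and the action on their six components is the regular action of $\mathfrak S_3$.

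Therefore $\Delta$ has a component $\Gamma$ on which the projection from $o$ has degree $3$, and the double cover of $\Gamma$ is the Galois closure of this projection. Since all components have even degree, $\Gamma$ is a quartic through $o$, and $\Delta=\Gamma\cup B$ with $B$ a smooth conic.

The Galois closure of a triple cover of $\PP^1$, viewed as a double cover, is branched exactly at the unramified points of the fibres of type $(2,1)$. In particular it has at most one branch point in each fibre. A node of $\Gamma$ would give two branch points in one fibre, so $\Gamma$ is smooth. The branch divisor is then $U=\Gamma\cap B$, and there are exactly eight fibres of type $(2,1)$. Let $R$ be the sum of their ramification points. By Hurwitz's formula the total ramification is $10$, so there is exactly one totally ramified point $p$.

Let $H=K_\Gamma$ be the class of a line, and let $G=H-o$ be the class of a fibre. Then
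\begin{equation}\label{lin}
U\sim 2H,\qquad U+2R\sim 8G,\qquad R+2p\sim H+2G .
\end{equation}
Eliminating $U$ and $R$ gives $4p\sim 4o$.

Suppose that $p\neq o$. Since $3p\sim H-o$, the divisor $4p$ is not canonical. Hence $h^0(4p)=2=h^0(3p)$, and $p$ is a base point of $|4p|$. This contradicts $4o\in|4p|$. So $p=o$, that is, $o$ is a hyperflex.

Choose coordinates in which $o=(1:0:0)$ and the tangent at $o$ is $t_0=0$. The equation of $\Gamma$ is $t_0x^3+c_2x^2+c_3x+c_4$, with binary forms $c_i$, and $t_0$ divides $c_2$ and $c_3$. After translating $x$ by a linear form, it becomes $t_0(x^3-3mx)-f$. In a fibre of type $(2,1)$, setting $t_0=1$, this cubic equals $(x+r)^2(x-2r)$ with $r^2=m$. So the conic $x^2=4m$ contains the eight points of $U$, and hence it coincides with $B$. In particular $m\neq 0$. Also $D\neq0$, since the general fibre is reduced.

The double cover of $\Gamma$ is obtained by extracting the square root of a binary octic whose divisor on $\Gamma$ is $U+2R$. It is thus defined by the square root $4G-R$ of the class of $U$. By \eqref{lin} with $p=o$, we have $4G-R\sim H$. So this cover is given by $\sqrt{x^2-4m}$. The double cover of $B\cong\PP^1$ is determined by its branch divisor $U$. These are also the covers attached to the conic bundle \eqref{X}, so the two generic conics are isomorphic.
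\end{proof}

\begin{corollary}
Let $Y\subset\PP^2\times\PP^2$ be a smooth divisor of bidegree $(2,2)$, and let $o$ be a smooth point of the discriminant of the first projection. Then $S_o$ is not stably rational over $K$.
\end{corollary}

\begin{proof}
By the Lefschetz theorem $Y$ has Picard number two, and the projection is a standard conic bundle. It is given by a symmetric $3\times3$ matrix $A$ of quadratic forms. Suppose that $S_o$ is stably rational, and keep the notation of the previous proof.

On $\Gamma$, the adjugate of $A$ has rank at most one and vanishes at the points of $U$. So it equals $(x^2-4m)N$, where $N$ is a nonzero symmetric matrix of sections of $\hol_\Gamma(2)$, of rank at most one. Choose $i$ with $N_{ii}\neq0$.

The double cover of $\Gamma$ is given by the square root of the cofactor $(x^2-4m)N_{ii}$, and also by $\sqrt{x^2-4m}$. Hence $N_{ii}=\sigma_i^2$ for a rational section $\sigma_i$ of $\hol_\Gamma(1)$. Put $\sigma_j=N_{ij}/\sigma_i$. Since $\sigma_j^2=N_{jj}$, every $\sigma_j$ is regular, so it is a linear form.

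The vector $A\sigma$ vanishes on the quartic $\Gamma$, and its entries are cubic forms. So $A\sigma=0$ on $\PP^2$, which contradicts $\det A\neq0$.
\end{proof}

The corollary concerns only the surfaces $S_o$. It does not show that $Y$ is stably irrational.

\section{Some remarks in the case $n\geq4$}

Theorem \ref{stable} holds in every dimension, and so does the existence of one-nodal examples.

\begin{proposition}
Let $n\geq3$, let $m$ be a nondegenerate quadratic form in $t_0,\dots,t_{n-2}$, and let $f$ be a general quartic form. Then $X_{m,f}$ has exactly one singular point, which is a node. Its blow-up at this point is a stably rational smooth Fano variety of dimension $n$.
\end{proposition}

\begin{proof}
As $f$ varies, the branch quartics have only two base points, given by $t_0=\dots=t_{n-2}=xu=0$. By Bertini's theorem the general one is smooth elsewhere. As in Proposition \ref{sing}, it is smooth at the base point with $u=0$, and it has a node at the base point $P$ with $x=0$.

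The blow-up of $X_{m,f}$ is a double cover of the blow-up of $\PP^n$ at $P$, branched along a smooth member of $|4H-2E|$. Its anticanonical class is the pull-back of $H+(n-2)(H-E)$, which is ample. Stable rationality is Theorem \ref{stable}.
\end{proof}

We do not know whether these varieties are irrational for $n\geq4$.

\end{document}
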